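\documentclass[11pt, oneside]{amsart}
\usepackage{amsmath,amssymb,amsthm,hyperref}

\newtheorem{lemma}{Lemma}[section]
\newtheorem{thm}[lemma]{Theorem}
\newtheorem{prop}[lemma]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[lemma]{Definition}
\newtheorem{rem}[lemma]{Remark}
\newtheorem{conv}[lemma]{Convention}

\newcommand{\calP}{\mathcal{P}}
\newcommand{\calF}{\mathcal{F}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\Prob}{\mathbb{P}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Fill}{\mathrm{Fill}}
\newcommand{\FV}{\mathrm{FV}}

\begin{document}

\title{Relatively hyperbolic groups are tree-graded on average}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that a group is hyperbolic relative to a family of subgroups exactly when their cosets can be joined into a random tree that stretches each edge of the Cayley graph by an amount with an exponential tail. The projections defined by this tree satisfy a distance formula in every dimension. It follows that each higher Dehn function of a relatively hyperbolic group is the maximum of those of its peripheral subgroups.
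\end{abstract}

\maketitle

\section*{Introduction}

The purpose of this paper is to compare relatively hyperbolic groups with tree-graded spaces at a finite scale, and to use the comparison to compute filling volumes in all dimensions. By work of Dru\c{t}u, Osin and Sapir \cite{DS}, relative hyperbolicity means that the group becomes tree-graded in its asymptotic cones. Sisto \cite{Si1} showed that two features of tree-graded spaces are already visible in the Cayley graph: projections onto peripheral cosets satisfy coarse forms of the tree-graded axioms, and distances are given by a formula in the style of Masur and Minsky \cite{MM}. In both cases each coset contributes an error, and the distance formula needs a threshold to discard these errors. We remove them by choosing the projections at random.

Let $G$ be a finitely generated group and let $\calP$ consist of the left cosets of subgroups $H_1,\dots,H_m$. We work in a graph $X$ which is the Cayley graph if $m=1$, and in general is made of $m$ copies of it, so that the cosets are disjoint. A \emph{relative spanning tree} $T$ is a set of bridges that join the cosets in the pattern of a tree. It defines a tree-graded metric $d_T\geq d$ and retractions $\pi_P\colon X\to P$. Precise definitions are in Convention \ref{setup} and Definition \ref{rst}.

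\begin{thm}\label{introchar}
The following are equivalent.
\begin{enumerate}
\item $G$ is hyperbolic relative to $H_1,\dots,H_m$.
\item There are a random relative spanning tree $T$ and a constant $C$ such that $\Prob(d_T(x,y)>t)\leq Ce^{-t/C}$ for all edges $xy$ of $X$ and all $t\geq0$.
\item There is a random relative spanning tree $T$ such that $\Prob(d_T(x,y)>t)=o(1/t)$, uniformly over the edges $xy$ of $X$.
\end{enumerate}
\end{thm}

The condition $o(1/t)$ is sharp, because $\Z^2$ has a random spanning tree with tail $O(1/t)$. Theorem \ref{main} adds a deterministic condition to the list.

A distance is the filling volume of a $0$-cycle. Our second result is a distance formula for cycles of positive dimension, with coefficients in any normed abelian group. A simplicial chain has \emph{scale} $r$ if its simplices have diameter at most $r$. We write $|z|$ for the mass of $z$, and $\Fill^R_Z(z)$ for the infimum of the masses of its fillings of scale $R$ with vertices in $Z$.

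\begin{thm}[Distance formula in all dimensions]\label{formula}
Let $G$ be hyperbolic relative to $H_1,\dots,H_m$. The random tree can be chosen so that, for some constant $K$, each $\pi_P$ is $K$-Lipschitz and within distance $K$ of a closest-point projection, and so that the following holds. For all integers $k,r\geq1$ there is $C$ such that, if $z$ is a $k$-cycle of scale $r$ in $X$, then with probability at least $1/2$ we have $\sum_P|\pi_Pz|\leq C|z|$ and
\begin{equation}\label{fillformula}
\sum_{P\in\calP}\Fill^{KR}_P(\pi_Pz)\ \leq\ \Fill^R_X(z)\ \leq\ \sum_{P\in\calP}\Fill^R_P(\pi_Pz)+C|z|
\end{equation}
for all $R\geq 5Kr$.
\end{thm}

This determines the higher isoperimetric functions of relatively hyperbolic groups. Let $\FV^{k+1}$ be the filling function for integral $k$-cycles, and let $\delta^k$ be the $k$-th order Dehn function, which measures fillings of $k$-spheres by balls.

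\begin{thm}\label{dehn}
Let $G$ be of type $F_{k+1}$ and hyperbolic relative to $H_1,\dots,H_m$. Then
\[
\FV^{k+1}_G\simeq\max_i\FV^{k+1}_{H_i}\quad\text{if }k\geq1,
\qquad\qquad
\delta^k_G\simeq\max_i\delta^k_{H_i}\quad\text{if }k\geq2.
\]
\end{thm}

Subsection \ref{further} contains two more applications. One is the formula in dimension $0$, which has no threshold and identifies the Lipschitz free space of $G$. The other computes $H^k(G;\ell^pG)$ from the peripheral subgroups for all $k\geq2$ and all large $p$.

For hyperbolic spaces, random tree-like approximations with bounded expected distortion were obtained by Krauthgamer and Lee \cite{KL} and by Gartland \cite{Ga}, using the boundary at infinity. Gartland deduced that infinite hyperbolic groups have Lipschitz free space $\ell^1$. Our construction is different: each coset picks a parent independently from a short list. Tree-graded approximations of configurations of bounded size appear in \cite{Si2}. The converse direction of Theorem \ref{introchar} is related to the fact that a long cycle embeds badly in trees \cite{RR}.

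For hyperbolic groups, Theorem \ref{dehn} is Lang's linear isoperimetric inequality \cite{La}; see \cite{Mi} for rational and real coefficients, and \cite{MY} for a relative inequality with those coefficients. The classical Dehn function of a relatively hyperbolic group was treated by Farb \cite{Fa} and Osin \cite{Os}. In higher dimensions the closest result we know of is due to Ji and Ramsey \cite{JR}, who showed that the existence of polynomial bounds in all dimensions passes from the peripheral subgroups to the group.

\section{Background on relatively hyperbolic groups}

\begin{conv}\label{setup}
Fix a group $G$ with a finite generating set, and subgroups $H_1,\dots,H_m$ with $m\geq1$. The trivial subgroup is allowed. Graphs are identified with their vertex sets. Let $X=G\times\{1,\dots,m\}$ be the Cartesian product of the Cayley graph with a complete graph, and let $d$ be its metric. The sets $gH_i\times\{i\}$ are called \emph{pieces}. They form a partition $\calP$ of $X$, and $P(x)$ is the piece containing $x$.
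\end{conv}

The map $X\to G$ changes distances by at most $1$ and takes pieces isometrically onto cosets. So the definition from \cite{DS} can be stated in terms of $X$.

\begin{defn}\label{relhyp}
The group $G$ is \emph{hyperbolic relative to} $H_1,\dots,H_m$ if, in each asymptotic cone of $X$, the non-empty ultralimits $\lim_\omega P_n$ of sequences of pieces have the following properties.

$(T_0)$ Each of them is closed and geodesic.

$(T_1)$ If $P_n\neq Q_n$ for $\omega$-almost all $n$, then $\lim_\omega P_n$ and $\lim_\omega Q_n$ share at most one point.

$(T_2)$ Every simple geodesic triangle lies in one of them.
\end{defn}

This agrees with the other standard definitions, see \cite[Theorem 8.5]{DS} and \cite{Hr}.

Let $Y$ be the graph with vertex set $\calP$ in which two distinct pieces are adjacent when an edge of $X$ joins them. The map $g\mapsto P(g,1)$ is a quasi-isometry from the coned-off graph $\hat G$ to $Y$. For each piece $Q$ fix a closest-point projection $p_Q\colon X\to Q$. For $x,y\in X$ we write
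\[
d_Q(x,y)=d(p_Q(x),p_Q(y)),\qquad d_Y(x,y)=d_Y(P(x),P(y))\leq d(x,y).
\]
We will use relative hyperbolicity only through the following known facts.

\begin{prop}\label{known}
If $G$ is hyperbolic relative to $H_1,\dots,H_m$, then there is $c\geq1$ such that:
\begin{enumerate}
\item $Y$ is Gromov hyperbolic;
\item $d_Q(x,y)\leq c$ if $x,y$ are adjacent, or lie in a common piece other than $Q$;
\item $d_Q(x,y)\leq c$ if some geodesic of $Y$ from $P(x)$ to $P(y)$ stays at distance at least $c$ from $Q$.
\end{enumerate}
\end{prop}

\begin{proof}
The graph $\hat G$ is hyperbolic \cite{Fa,DS}, which gives (1). Closest-point projections onto peripheral cosets are uniformly coarsely Lipschitz and take the other cosets to uniformly bounded sets \cite[Lemma 2.3 and proof of Theorem 2.14]{Si1}, which gives (2). If two elements have sufficiently distant projections to a coset, then all geodesics of $\hat G$ between them have an edge in that coset \cite[\S1.1]{Si1}. With the stability of quasi-geodesics \cite[III.H.1.7]{BH}, this gives (3).
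\end{proof}

\subsection{Paths of pieces and projections}

In this subsection $G$ is relatively hyperbolic. Fix a piece $O$. The \emph{height} of a piece is $h(P)=d_Y(O,P)$, and we set $h(x)=h(P(x))$. Let
\[
(P\cdot P')=\tfrac12\big(h(P)+h(P')-d_Y(P,P')\big)\leq\min\{h(P),h(P')\}.
\]
Since $Y$ is hyperbolic, there is an integer $\delta\geq1$ with the following property: on any two geodesics from $O$ to $P$ and $P'$, the vertices of height $t$ are at distance at most $\delta$ whenever $t\leq(P\cdot P')$.

\begin{lemma}\label{paths}
Let $x,y\in X$ and $Q\in\calP$.
\begin{enumerate}
\item If a path of length at most $n$ in $Y$ joins $P(x)$ to $P(y)$ and avoids $Q$, then $d_Q(x,y)\leq c(2n+1)$.
\item If $d_Y(x,y)\leq n$ and $h(x),h(y)<h(Q)$, then $d_Q(x,y)\leq c(2n+6\delta+3)$.
\item If $d_Y(x,y)\leq n$ and $d_P(x,y)\leq B$ for all $P\in\calP$, then $d(x,y)\leq(n+1)(B+2cn+1)$.
\end{enumerate}
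\end{lemma}

\begin{proof}
(1) Apply Proposition \ref{known}(2) once for each vertex and once for each edge of the path.

(2) Let $g=(P(x)\cdot P(y))$ and $t=\max\{0,\lfloor g\rfloor-\delta\}$. Descend from $P(x)$ and from $P(y)$ along geodesics towards $O$ until height $t$, and join the two endpoints by a geodesic. This last geodesic is trivial if $t=0$. Otherwise it has length at most $\delta$, so it stays at height at most $g$. The whole path has length at most $n+3\delta+1$ and stays below $h(Q)$, so (1) applies.

(3) Let $Q_0,\dots,Q_l$ be a geodesic from $P(x)$ to $P(y)$. Choose $u_i,v_i\in Q_i$ with $u_0=x$, $v_l=y$ and $v_i$ adjacent to $u_{i+1}$. As in (1), $d(p_{Q_i}(x),u_i)\leq2ci$ and $d(p_{Q_i}(y),v_i)\leq2c(l-i)$. Hence $d(u_i,v_i)\leq B+2cn$, and we sum over $i$.
\end{proof}

\section{A probabilistic definition of relative hyperbolicity}

The next definition makes sense for arbitrary subgroups $H_i$.

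\begin{defn}\label{rst}
A \emph{relative spanning tree} is a tree $T$ with vertex set $\calP$ in which each edge $\{P,Q\}$ is labelled by a \emph{bridge}, that is, a pair $\{u,v\}$ with $u\in P$ and $v\in Q$. We write $T[x,y]$ for the segment of $T$ from $P(x)$ to $P(y)$.

The \emph{projection} $\pi_P\colon X\to P$ is the identity on $P$. It sends $x\notin P$ to the endpoint in $P$ of the first bridge on the segment from $P$ to $P(x)$. Finally,
\[
d_T(x,y)=\sum_{P\in\calP}d(\pi_P(x),\pi_P(y))+\sum_{\text{bridges }\{u,v\}\text{ of }T[x,y]}d(u,v).
\]
\end{defn}

\begin{rem}\label{broken}
If $P$ is not on $T[x,y]$ then $\pi_P(x)=\pi_P(y)$. So $d_T(x,y)$ is the length of the broken path from $x$ to $y$ through the endpoints of the bridges of $T[x,y]$. In particular $d\leq d_T$, and if $P$ is on $T[x,y]$ then $\pi_P(x)$ and $\pi_P(y)$ are within distance $d_T(x,y)$ of both $x$ and $y$.
\end{rem}

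For a finite set $\sigma\subseteq X$, let $n_T(\sigma)$ be the number of edges of the subtree spanned by the pieces that meet $\sigma$. Thus $n_T(x,y)$ is the length of $T[x,y]$.

\subsection{Technical lemmas}\label{construction}

In this subsection $G$ is relatively hyperbolic, and we construct the random tree. For each piece $P\neq O$ fix an adjacent piece $P^-$ of height $h(P)-1$, and adjacent points $e_P\in P$ and $e_P^-\in P^-$. We call $P,P^-,P^{--},\dots,O$ the \emph{standard geodesic} from $P$.

\begin{lemma}\label{standard}
There is an integer $L\geq1$ with the following property. Let $1\leq t\leq(P\cdot P')-\delta$, and let $Q_t,Q'_t$ be the pieces of height $t$ on the standard geodesics from $P$ and $P'$. Then $d(e^-_{Q_t},e_{Q'_t})\leq L$.
\end{lemma}

\begin{proof}
Set $u=e^-_{Q_t}$ and $u'=e^-_{Q'_t}$. These points have height $t-1$, and $d_Y(u,u')\leq\delta$. By Lemma \ref{paths}(3) it is enough to bound $d_Q(u,u')$ for all $Q$ in terms of $c$ and $\delta$. If $h(Q)\geq t$, use Lemma \ref{paths}(2). If $h(Q)<t$, go up from $Q_t$ along its standard geodesic to height $t+\delta$, cross to the other standard geodesic in at most $\delta$ steps, and go down to $Q'_t$. This path has length at most $3\delta$ and stays at height at least $t$. By Lemma \ref{paths}(1), $d_Q(u,u')\leq c(6\delta+3)$.
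\end{proof}

With this $L$, set
\[
A_P=\{a\in X: d(a,e_P)\leq L,\ h(a)<h(P)\}\qquad(P\neq O).
\]
This set contains $e^-_P$. Since $X$ has bounded degree, it has at most $N$ elements for some $N$ independent of $P$.

\begin{defn}
Choose points $a_P\in A_P$ uniformly and independently. The \emph{random tree} $T$ is the one with bridges $\{e_P,a_P\}$, for $P\neq O$.
\end{defn}

Each piece other than $O$ has exactly one parent, which has smaller height, so $T$ is a tree. The \emph{trajectory} of $x$ is the sequence given by $x_0=x$ and $x_{i+1}=a_{P(x_i)}$, stopped when it reaches $O$. For an integer $s\geq0$, let $\rho_s(x)$ be its first term of height at most $s$. Each step lowers the height by at least $1$ and at most $L$, so
\begin{equation}\label{window}
s-L<h(\rho_s(x))\leq s\qquad\text{if }h(x)\geq s.
\end{equation}
We have $\pi_O=\rho_0$, and for a piece $P$ of height $s\geq1$ we have
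\begin{equation}\label{pirho}
\pi_P(x)=\begin{cases}\rho_s(x)&\text{if }\rho_s(x)\in P,\\ e_P&\text{otherwise.}\end{cases}
\end{equation}
Also, Proposition \ref{known}(2) gives
\begin{equation}\label{step}
d_Q(x_i,x_{i+1})\leq c(L+1)\qquad\text{if }x_i\notin Q.
\end{equation}

Along a trajectory $|i-j|\leq d_Y(x_i,x_j)\leq L|i-j|$. By stability of quasi-geodesics there is $M$ such that the pieces of any subsequence $x_i,x_{i+1},\dots,x_j$ are at Hausdorff distance at most $M$ from any geodesic of $Y$ whose endpoints are within $1$ of $P(x_i)$ and $P(x_j)$. In particular, the trajectories of two adjacent points are $M$-close to one geodesic starting at $O$. If $x,y$ are adjacent, then either $\rho_s$ fixes both or \eqref{window} applies to both. Therefore
\begin{equation}\label{fellow}
d_Y(\rho_s(x),\rho_s(y))\leq J:=L+4M\qquad\text{if $x,y$ are adjacent.}
\end{equation}

The next two lemmas hold for every choice of the points $a_P$, with constants independent of that choice.

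\begin{lemma}\label{lip}
The maps $\rho_s$ and $\pi_P$ are uniformly Lipschitz.
\end{lemma}

\begin{proof}
Let $x,y$ be adjacent, and set $u=\rho_s(x)$ and $v=\rho_s(y)$. By \eqref{fellow} and Lemma \ref{paths}(3), a uniform bound on $d_Q(u,v)$ for all $Q$ gives a uniform bound $K_0$ on $d(u,v)$.

If $h(Q)>s$, use Lemma \ref{paths}(2). Suppose that $h(Q)\leq s$, and set $t=s+L+J$. There are at most $L+J$ steps from $\rho_t(x)$ to $u$, and each starts above height $s$. By \eqref{step}, $d_Q(\rho_t(x),u)\leq c(L+1)(L+J)$, and the same holds for $y$ and $v$. It remains to bound $d_Q(\rho_t(x),\rho_t(y))$. If $\rho_t$ fixes $x$ and $y$, this is at most $c$. Otherwise both $\rho_t(x)$ and $\rho_t(y)$ have height greater than $s+J$, by \eqref{window}. A geodesic between their pieces has length at most $J$, so it avoids $Q$ and Lemma \ref{paths}(1) applies.

Now let $P$ have height $s\geq1$. In view of \eqref{pirho}, we only have to bound $d(u,e_P)$ when $u\in P$ and $v\notin P$. Set $v'=v$ if $h(v)<s$, and $v'=e^-_{P(v)}$ otherwise. Then $v'$ and $e_P^-$ have height less than $s$, and $d_Y(v',e^-_P)\leq J+2$. Hence
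\begin{align*}
d(u,e_P)&\leq d_P(u,v)+d_P(v,v')+d_P(v',e^-_P)+d_P(e_P^-,e_P)\\
&\leq cK_0+2c+c(2J+6\delta+7)+c.\qedhere
\end{align*}
\end{proof}

\begin{lemma}\label{close}
The distance $d(\pi_Q(x),p_Q(x))$ is uniformly bounded.
\end{lemma}

\begin{proof}
Let $x_i,\dots,x_j$ be consecutive terms of a trajectory, none of them in $Q$. Boundedly many of them have height within $c+M$ of $h(Q)$, and \eqref{step} controls the steps that involve those terms. The other terms form at most two consecutive blocks. A geodesic joining the ends of such a block stays at distance at least $c$ from $Q$, so Proposition \ref{known}(3) applies to it. Thus $d_Q(x_i,x_j)$ is uniformly bounded.

If the trajectory of $x$ meets $Q$, it does so at $\pi_Q(x)$, and we apply this bound to the preceding terms, followed by \eqref{step}. Otherwise $\pi_Q(x)=e_Q$. In this case the trajectories of $x$ and $a_Q$ both avoid $Q$ and end in $O$, so $d_Q(x,a_Q)$ is uniformly bounded. Finally, $d_Q(a_Q,e_Q)\leq cL$.
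\end{proof}

Fix $K\geq L$ that serves as the constant in Lemmas \ref{lip} and \ref{close}. For adjacent $x,y$ we get
\begin{equation}\label{dn}
d_T(x,y)\leq2K(n_T(x,y)+1).
\end{equation}
We now show that neighbouring trajectories merge quickly.

\begin{lemma}\label{merge}
There is $C_0$ such that $\Prob(n_T(x,y)\geq t)\leq C_0e^{-t/C_0}$ for all adjacent $x,y$ and all $t\geq0$.
\end{lemma}

\begin{proof}
Say that $x$ and $y$ \emph{have met by level} $s$ if $s\leq0$ or if $\rho_s(x)$ and $\rho_s(y)$ lie in the same piece. They have then met by all lower levels too. Set $s_0=\min\{h(x),h(y)\}$ and $l=L+J+\delta+1$.

Let $l<s\leq s_0$, and condition on the points $a_Q$ with $h(Q)>s$. This determines the pieces $P\ni\rho_s(x)$ and $P'\ni\rho_s(y)$. Set $t=s-l+1$. By \eqref{window} and \eqref{fellow},
\[
(P\cdot P')\geq s-L-J=t+\delta.
\]
Let $Q_t,Q'_t$ be as in Lemma \ref{standard}. That lemma shows that $e^-_{Q_t}$ belongs to $A_{Q'_t}$ as well as to $A_{Q_t}$. Consider the event that
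\begin{itemize}
\item $a_Q=e^-_Q$ for all pieces $Q$ of height greater than $t$ on the standard geodesics from $P$ and $P'$, and
\item $a_{Q_t}=a_{Q'_t}=e^-_{Q_t}$.
\end{itemize}
It prescribes the choices of at most $2l$ pieces, all of height at most $s$, so its conditional probability is at least $N^{-2l}$. When it occurs, both trajectories pass through $e^-_{Q_t}$, so $x$ and $y$ have met by level $s-l$.

By induction on $j$, the probability that $x$ and $y$ have not met by level $s_0-jl$ is at most $(1-N^{-2l})^j$. If they have met by that level, then $n_T(x,y)\leq2jl+1$.
\end{proof}

\subsection{Main result}

\begin{thm}\label{main}
Conditions $(1)$, $(2)$ and $(3)$ of Theorem \ref{introchar} are equivalent to each other and to the following one.
\begin{enumerate}
\item[(4)] There is a function $\varphi(n)=o(n)$ such that, for each set $F$ of at most $n$ edges of $X$, some relative spanning tree $T$ satisfies $d_T(x,y)\leq\varphi(n)$ for all $xy\in F$.
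\end{enumerate}
When they hold, one can take $\varphi(n)=O(\log n)$.
\end{thm}

\begin{proof}
$(1)\Rightarrow(2)$ follows from Lemma \ref{merge} and \eqref{dn}, and $(2)\Rightarrow(3)$ is clear.

$(3)\Rightarrow(4)$: Let $\eta(t)$ be the supremum of $\Prob(d_T(x,y)>t)$ over all edges, and let $\varphi(n)$ be the least positive integer $t$ with $n\eta(t)<1$. The union bound provides the required tree. For each $\varepsilon>0$ we have $n\eta(\varepsilon n)\to0$, so $\varphi(n)=o(n)$. Under (2) we get $\varphi(n)=O(\log n)$.

$(4)\Rightarrow(1)$: Given $T$ and $P$, a \emph{branch} at $P$ is the union of the pieces in a component of $T\setminus\{P\}$. The map $\pi_P$ is constant on each branch, and we call its value the \emph{foot} of the branch. Remark \ref{broken} gives:
\begin{itemize}
\item[$(*)$] if $x$ lies in a branch and $y$ does not lie in that branch, then $x$ is within distance $d_T(x,y)$ of its foot.
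\end{itemize}
Fix an asymptotic cone, with ultrafilter $\omega$ and scaling factors $r_n$. All asymptotics below are along $\omega$. In each of three steps we specify a set of $O(r_n)$ edges, and use (4) to find a tree $T_n$ with $d_{T_n}\leq u_n=o(r_n)$ on those edges.

$(T_0)$ Ultralimits of subsets are closed. Let $\gamma_n$ be a geodesic of length $O(r_n)$ with endpoints in $P_n$, and choose $T_n$ for its edges. By $(*)$, a maximal subpath of $\gamma_n$ in a single branch at $P_n$ has both endpoints within $u_n$ of the foot, so it has length at most $2u_n$. Hence $\gamma_n$ lies in the $2u_n$-neighbourhood of $P_n$, and its ultralimit lies in $\lim_\omega P_n$.

$(T_1)$ Let $P_n\neq Q_n$. Two points in the intersection of the ultralimits are represented by $x_n,y_n\in P_n$ that are joined to $Q_n$ by paths of length $o(r_n)$. Choose $T_n$ for the edges of these paths. Both paths enter the branch at $P_n$ that contains $Q_n$, so by $(*)$ both pass within $u_n$ of its foot. Hence $d(x_n,y_n)=o(r_n)$.

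$(T_2)$ We prove that every injective Lipschitz loop $\gamma$ in the cone, parametrized by $\R/\Z$, lies in an ultralimit of pieces. Let $\Lambda$ exceed its Lipschitz constant.

First, $\gamma$ is the pointwise ultralimit of closed edge paths $\gamma_n$ with $\Lambda r_n$-Lipschitz parametrizations. To see this, represent $\gamma(t)$ by $(x_n(t))$ for each rational $t$. Let $j(n)$ be the largest $j\leq n$ such that consecutive points $x_n(i/j!)$ are at distance at most $\Lambda r_n/j!$, and let $\gamma_n$ be the geodesic polygon through those points. Since $j(n)\to\infty$, the ultralimit agrees with $\gamma$ at rational times, and hence everywhere.

Choose $T_n$ for the edges of $\gamma_n$, and let $v_n(t)$ be the vertex most recently visited by $\gamma_n$ at time $t$. The image of Lebesgue measure under $t\mapsto P(v_n(t))$ is a finitely supported probability measure on the tree $T_n$. So it has a centroid: a piece $P_n$ at which every branch has measure at most $1/2$.

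Fix $t$. We claim that $\gamma(t)\in\lim_\omega P_n$. This is clear if $v_n(t)\in P_n$ for almost all $n$. Otherwise, consider the maximal interval around $t$ on which $v_n$ stays in one branch at $P_n$. Its endpoints satisfy $a_n\leq t\leq b_n\leq a_n+1/2$. By $(*)$, both $\gamma_n(a_n)$ and $\gamma_n(b_n)$ are within $u_n+1$ of the foot of the branch. The limits $a,b$ of $a_n,b_n$ therefore satisfy $\gamma(a)=\gamma(b)\in\lim_\omega P_n$. As $\gamma$ is injective and $0\leq b-a\leq1/2$, we get $a=t=b$.
\end{proof}

\begin{rem}
In (3) one cannot replace $o(1/t)$ by $O(1/t)$, as the familiar random quadtree shows. Let $G=\Z^2$ and $H_1=\{0\}$. Translate the nested partitions into dyadic squares by a Haar-random pair of $2$-adic integers. Join the lower left corner of each square to that of the next larger square, when the two differ. This is almost surely a spanning tree. Two adjacent points lie in a common square of side $2^j$ with probability $1-2^{-j}$, and in that case $d_T=O(2^j)$.
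\end{rem}

\begin{rem}
The group structure played no role. The implication $(4)\Rightarrow(1)$ holds for any connected graph with a partition of its vertices. The construction of $T$ needs only bounded degree and the conclusions of Proposition \ref{known}.
\end{rem}

\section{Distance formula in all dimensions}

From now on $G$ is hyperbolic relative to $H_1,\dots,H_m$, and $T$ is the random tree of Subsection \ref{construction}.

For a metric space $Z$, let $\Delta(Z)$ be the simplicial complex of all finite subsets of $Z$. A \emph{chain in} $Z$ is a finite oriented simplicial chain in $\Delta(Z)$, and a simplex with a repeated vertex is zero. The coefficients lie in an abelian group with a symmetric subadditive norm, and the mass of a chain is the sum of the norms of its coefficients. A map of sets induces a chain map, denoted by the same letter, which does not increase mass. Constant maps induce zero in positive degrees. The operators below are defined over $\Z$, so they act on chains with any coefficients.

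\begin{lemma}\label{median}
Let $\sigma$ be a $k$-simplex in $X$. If $k\geq1$, then $\pi_P\sigma\neq0$ for at most $n_T(\sigma)+1$ pieces $P$. If $k\geq2$, then $\pi_P\sigma\neq0$ for at most one piece $P$.
\end{lemma}

\begin{proof}
If $\pi_P\sigma\neq0$, then $P$ lies on $T[x,y]$ for all distinct vertices $x,y$ of $\sigma$. This gives the first claim. The second follows because the three sides of a triangle in a tree have only one common vertex.
\end{proof}

So $\Pi=\sum_P\pi_P$ is defined on chains of positive degree. We show that it is homotopic to the identity through chains of bounded scale.

\begin{lemma}\label{homotopy}
There are constants $b_k$ and, for each outcome of $T$, a linear map $\Psi$ of degree $+1$ on chains in $X$ such that
\[
\mathrm{id}-\Pi=\partial\Psi+\Psi\partial\qquad\text{in positive degrees.}
\]
If $\sigma$ is a $k$-simplex of scale $r$, with $k,r\geq1$, then $\Psi\sigma$ has scale $5Kr$ and $|\Psi\sigma|\leq b_k\,n_T(\sigma)$.
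\end{lemma}

\begin{proof}
Let $\bar e_P$ be the constant map with value $e_P$. For $s\geq1$ define a chain map
\[
\Theta_s=\rho_s-\rho_{s-1}-\sum_{h(P)=s}(\pi_P-\bar e_P).
\]
By \eqref{pirho}, only the pieces that meet the set $\rho_s(\sigma)$ contribute to the sum on a simplex $\sigma$. So $|\Theta_s\sigma|\leq k+3$ if $\dim\sigma=k\geq1$, and $\Theta_s\sigma$ is a chain in the set
\[
V_s(\sigma)=\rho_s(\sigma)\cup\{e_P,a_P: h(P)=s,\ P\cap\rho_s(\sigma)\neq\emptyset\}.
\]

We define $\Psi_s$ with $\Theta_s=\partial\Psi_s+\Psi_s\partial$ by induction on the degree. Let $x$ be a vertex. If $\rho_s(x)$ lies in a piece $P$ of height $s$, then $\Theta_sx=e_P-a_P$ and we set $\Psi_sx=[a_P,e_P]$. Otherwise $\Theta_sx=0$ and we set $\Psi_sx=0$. If $\dim\sigma=k\geq1$, then $\Theta_s\sigma-\Psi_s\partial\sigma$ is a cycle. Let $\Psi_s\sigma$ be the cone over this cycle with apex $\rho_s(x)$, where $x$ is the first vertex of $\sigma$ in a fixed ordering of $X$. By induction $\Psi_s\sigma$ is a chain in $V_s(\sigma)$ of mass at most $b_k$, where $b_0=1$ and $b_k=k+3+(k+1)b_{k-1}$.

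Let $k\geq1$. Then $\Theta_s\sigma=0$ and $\Psi_s\sigma=0$ in each of the following cases.
\begin{itemize}
\item No point of $\rho_s(\sigma)$ has height $s$. Then $\Theta_s$ vanishes on all faces of $\sigma$, and $\Psi_s$ vanishes on its vertices.
\item The set $\rho_s(\sigma)$ lies in one piece $P$ of height $s$. Then $\rho_s=\pi_P$ on $\sigma$, and $\rho_{s-1}$ is constant on $\sigma$. So $\Theta_s$ vanishes on the faces of positive dimension, and $\Psi_s$ takes the same value on all the vertices.
\end{itemize}
Thus if $\Psi_s\sigma\neq0$, there are a piece $P$ of height $s$ and vertices $x,y$ of $\sigma$ with $\rho_s(x)\in P$ and $\rho_s(y)\notin P$. The bridge $\{e_P,a_P\}$ then lies on $T[x,y]$. Different values of $s$ give different bridges, so $\Psi_s\sigma\neq0$ for at most $n_T(\sigma)$ values of $s$.

For such an $s$, every piece $P$ of height $s$ that meets $\rho_s(\sigma)$ admits vertices $x,y$ as above. By \eqref{pirho},
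\[
d(\rho_s(x),e_P)=d(\pi_P(x),\pi_P(y))\leq Kr.
\]
So $V_s(\sigma)$ lies within $Kr+L\leq2Kr$ of $\rho_s(\sigma)$, which has diameter at most $Kr$. Hence $V_s(\sigma)$ has diameter at most $5Kr$.

Set $\Psi=\sum_{s\geq1}\Psi_s$. On each simplex $\rho_s$ is the identity for large $s$, and $\rho_0=\pi_O$. So $\sum_s\Theta_s$ telescopes to $\mathrm{id}-\Pi$ in positive degrees.
\end{proof}

\begin{proof}[Proof of Theorem \ref{formula}]
The assertions about the maps $\pi_P$ are Lemmas \ref{lip} and \ref{close}.

The vertices of a $k$-simplex $\sigma$ of scale $r$ lie in a connected subgraph of $X$ with at most $kr$ edges. So Lemma \ref{merge} bounds $\E\,n_T(\sigma)$ in terms of $k$ and $r$. By Lemmas \ref{median} and \ref{homotopy} there is $C=C(k,r)$ with
\[
\E\Big(\sum_P|\pi_Pz|+|\Psi z|\Big)\leq\frac C2\,|z|.
\]
By Markov's inequality the expression in brackets is at most $C|z|$ with probability at least $1/2$. Since $z=\sum_P\pi_Pz+\partial\Psi z$, this gives the second inequality in \eqref{fillformula}.

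For the first, let $u$ be a filling of $z$ of scale $R$. Then $\pi_Pu$ is a filling of $\pi_Pz$ in $P$ of scale $KR$. As $u$ has degree at least $2$, Lemma \ref{median} gives $\sum_P|\pi_Pu|\leq|u|$.
\end{proof}

\subsection{Higher Dehn functions}

We recall the definitions from \cite{AWP,BBFS,ABDY}. A group $\Gamma$ of type $F_{k+1}$ acts freely and cocompactly on a $k$-connected simplicial complex $W$. For an integral $k$-cycle $w$ in $W$, let $\Fill_W(w)$ be the least mass of an integral filling. Then $\FV_\Gamma^{k+1}(n)$ is the supremum of $\Fill_W(w)$ over all $w$ with $|w|\leq n$.

A map from a $j$-sphere or $j$-ball to the $j$-skeleton of a complex is \emph{admissible} if the preimage of the open $j$-cells is a finite disjoint union of open balls, each mapped homeomorphically onto a cell. Its \emph{volume} is the number of these balls. The number $\delta^k_\Gamma(n)$ is the supremum, over admissible $k$-spheres in $W$ of volume at most $n$, of the least volume of an admissible extension to the ball.

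For $k\geq2$ this least volume equals $\Fill_W(w)$, where $w$ is the cycle that the sphere represents. Indeed, by the Hurewicz theorem $\pi_k(W^{(k)})$ is the group of $k$-cycles. So if $w=\partial u$, then the sphere is homotopic inside $W^{(k)}$ to a sum of $|u|$ boundaries of cells, and this homotopy has no volume.

We write $f\preceq g$ if $f(n)\leq Cg(Cn)+Cn$ for some $C$, and $f\simeq g$ if also $g\preceq f$. Up to $\simeq$, both functions depend only on $\Gamma$. To treat them together, define the \emph{size} of a cycle to be either its mass or, for $k\geq2$, the least volume of an admissible sphere representing it. Size is at least mass. In both cases the function we want is
\[
D_\Gamma(n)=\sup\{\Fill_W(w): w\text{ has size at most }n\}.
\]
The next two lemmas are standard, and we include the short proofs.

\begin{lemma}\label{superadd}
There is $C$ such that $\sum_jD_\Gamma(n_j)\leq D_\Gamma(n)+Cn$ whenever $\sum_jn_j\leq n$.
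\end{lemma}

\begin{proof}
If $\Gamma$ is finite, the $k$-cycles form a free abelian group of finite rank, so $\Fill_W(w)\leq C|w|$. Let $\Gamma$ be infinite. Given cycles $w_1,w_2$, translate one of them so that the distance between their supports exceeds $v=\Fill_W(w_1)+\Fill_W(w_2)$. If a filling of $w_1+w_2$ had mass less than $v$, no component of its support could meet both cycles. It would then split into fillings of $w_1$ and $w_2$, which is impossible. The size of $w_1+w_2$ is at most the sum of the sizes, since for $k\geq2$ two spheres can be joined by an arc at no cost in volume. So $D_\Gamma$ is superadditive.
\end{proof}

\begin{lemma}\label{compare}
Let $\Gamma$ act freely and isometrically, with finitely many orbits, on a metric space $Z$ with finite balls. There are a simplicial map $\alpha\colon W\to\Delta(Z)$ with image of some finite scale $r_0$, and a cellular map $\beta\colon\Delta(Z)^{(k+1)}\to W$, with the following properties. For each $r\geq r_0$ there are $C(r)$ and $R(r)$ such that:
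\begin{enumerate}
\item on each simplex of scale $r$, the map $\beta$ is admissible and has volume at most $C(r)$;
\item $\Fill_W(w)\leq C(r)\big(\Fill_Z^r(\alpha w)+|w|\big)$ for all integral $k$-cycles $w$ in $W$;
\item $\Fill_Z^{R(r)}(z)\leq\Fill_W(\beta z)+C(r)|z|$ for all integral $k$-cycles $z$ of scale $r$ in $Z$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $\alpha$ be induced by any equivariant map on vertices. The group acts freely on the ordered simplices of $\Delta(Z)$, with finitely many orbits in each dimension and scale. As $W$ is $k$-connected, we can choose admissible maps from the ordered simplices to $W$ by induction on the dimension, equivariantly and compatibly with faces. Fix a total order on $Z$, and define $\beta$ using the increasing ordering of each simplex. This gives (1).

Next, build a chain homotopy between $\mathrm{id}$ and $\beta\alpha$ in degrees at most $k$, one simplex at a time. At each step we must fill a reduced cycle of bounded mass in a bounded neighbourhood of the simplex. There are finitely many such cycles up to translation, so the fillings can be taken with the same two properties. Thus $\Fill_W(w-\beta\alpha w)\leq C|w|$. Applying $\beta$ to a filling of $\alpha w$ gives (2).

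Similarly, coning gives a chain homotopy between $\mathrm{id}$ and $\alpha\beta$ whose mass and scale are bounded on simplices of scale $r$. Applying $\alpha$ to a filling of $\beta z$ gives (3).
\end{proof}

\begin{proof}[Proof of Theorem \ref{dehn}]
By Proposition \ref{known}(2), each $H_i$ is a Lipschitz retract of $G$. So it is finitely generated and undistorted, and it has type $F_{k+1}$ because this property passes to quasi-retracts \cite{Al}. Apply Lemma \ref{compare} to $G$ acting on $X$, to get $W,\alpha,\beta$. Apply it also to $H_i$ acting on $H_i\times\{i\}$, and translate, to get $W_P,\alpha_P,\beta_P$ for every piece $P$, with uniform constants. Fix a sufficiently large scale $R$. We write $\lesssim$ for inequality up to a uniform factor.

Let $w$ be a $k$-cycle in $W$ of size at most $n$. Choose an outcome of $T$ that satisfies the conclusion of Theorem \ref{formula} for $z=\alpha w$. Let $n_P$ be the size of $w_P=\beta_P\pi_Pz$. We claim that $\sum_Pn_P\lesssim n$. If size means mass, this follows from $\sum_P|\pi_Pz|\leq C|z|$. In the other case let $f$ be a sphere of volume at most $n$ that represents $w$. Then $\beta_P\circ\pi_P\circ\alpha\circ f$ is an admissible sphere that represents $w_P$. Since $k\geq2$, Lemma \ref{median} shows that each $k$-simplex is collapsed by all but at most one of the maps $\pi_P$. The claim follows from Lemma \ref{compare}(1).

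Now Lemma \ref{compare}, formula \eqref{fillformula} and Lemma \ref{superadd} give, for a uniform $C'$,
\begin{align*}
\Fill_W(w)&\lesssim\Fill^R_X(z)+n\lesssim\sum_P\Fill^R_P(\pi_Pz)+n\\
&\lesssim\sum_P\Fill_{W_P}(w_P)+n\lesssim\sum_{i=1}^mD_{H_i}(C'n)+n.
\end{align*}
Hence $D_G\preceq\max_iD_{H_i}$.

Conversely, let $w$ be a $k$-cycle of size at most $n$ in $W_P$, and set $z=\alpha_Pw$. Then $\pi_Pz=z$, so
\[
\Fill_{W_P}(w)\lesssim\Fill^{KR}_P(z)+n\leq\Fill^R_X(z)+n\lesssim\Fill_W(\beta z)+n.
\]
The cycle $\beta z$ has size $\lesssim n$, so $D_{H_i}\preceq D_G$ for each $i$.
\end{proof}

For example, suppose that the peripheral subgroups are virtually abelian of maximal rank $\nu$, as for limit groups and for geometrically finite groups of isometries of real hyperbolic space. Then the functions in Theorem \ref{dehn} are equivalent to $n^{(k+1)/k}$ for $k<\nu$, and are linear for $k\geq\nu$.

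\subsection{Further applications of the random tree}\label{further}

With real coefficients we can average over $T$ and obtain deterministic statements. We begin with dimension $0$.

Let $\mu$ be a real $0$-chain in a metric space $Z$ whose coefficients sum to zero. Its \emph{transport norm} $\|\mu\|$ is the infimum of $\sum|t_j|\,d(x_j,y_j)$ over all ways of writing $\mu=\sum t_j(x_j-y_j)$. It does not change if $Z$ is enlarged, and $\|x-y\|=d(x,y)$. The completion is the \emph{Lipschitz free space} $\calF(Z)$. When $Z$ is a graph one can take $x_j,y_j$ adjacent, so a seminorm that is bounded on edges is bounded by a multiple of the transport norm.

For $\mu$ in $X$, let $\bar\pi_P\mu=\E\,\pi_P\mu$, and let $\hat\mu$ be the image of $\mu$ in $Y$. Each point has finitely many possible trajectories, so these expectations are finite sums.

\begin{thm}
The map $\mu\mapsto\big((\bar\pi_P\mu)_P,\hat\mu\big)$ extends to an isomorphism
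\[
\calF(X)\cong\Big(\bigoplus_{P\in\calP}\calF(P)\Big)_{\ell^1}\oplus\calF(Y).
\]
In particular, up to a bounded multiplicative factor,
\[
d(x,y)\asymp\sum_{P\in\calP}\|\bar\pi_Px-\bar\pi_Py\|+d_Y(x,y).
\]
If the $H_i$ have infinite index, then $\calF(G)$ is isomorphic to the $\ell^1$-sum of countably infinitely many copies of $\R\oplus\calF(H_1)\oplus\dots\oplus\calF(H_m)$.
\end{thm}

\begin{proof}
For adjacent $x,y$, the image of $x-y$ has norm at most $\E\,d_T(x,y)+1$. So the map is bounded.

For $P\neq O$, let $\hat\mu(T_P)$ be the sum of the coefficients of $\hat\mu$ over $P$ and its descendants in $T$. Following each point along its trajectory gives
\[
\mu=\sum_P\pi_P\mu+\sum_{P\neq O}\hat\mu(T_P)\,(e_P-a_P).
\]
Taking expectations, we get $\|\mu\|\leq\sum_P\|\bar\pi_P\mu\|+L\,\E\sum_{P\neq O}|\hat\mu(T_P)|$. The last expectation is a seminorm in $\hat\mu$. On an edge of $Y$ that comes from an edge $xy$ of $X$, it equals $\E\,n_T(x,y)$. By Lemma \ref{merge} it is at most a constant times $\|\hat\mu\|$, so our map is bounded below.

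If $\mu$ is supported in $P$, then $\bar\pi_P\mu=\mu$ and all other coordinates of its image vanish. So the range contains the first summand. It is closed and has dense projection to $\calF(Y)$, so the map is onto.

For the last claim, consider the map
\[
\hat\mu\mapsto\big(\E[\mathbf 1_{\{a_P\in Q\}}\,\hat\mu(T_P)]\big)_{P,Q},
\]
indexed by the pairs with $P\neq O$ and $d_Y(P,Q)\leq L$. The estimate above shows that it is bounded from $\calF(Y)$ to $\ell^1$. Sending the basis vector $(P,Q)$ to $P-Q$ gives a bounded left inverse. An infinite-dimensional complemented subspace of $\ell^1$ is isomorphic to $\ell^1$ \cite{Pe}, so $\calF(Y)\cong\ell^1$.

It remains to compare $X$ with $G$ when $m>1$. The differences $(g,i)-(g,1)$ with $i>1$ span a copy of $\ell^1$ complementary to $\calF(G)$, so $\calF(X)\cong\calF(G)\oplus\ell^1$. This is isomorphic to $\calF(G)$, because the free space of any infinite metric space contains a complemented copy of $\ell^1$ \cite{CDW}.
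\end{proof}

So far the applications have used only the first moment of $n_T$. The exponential tail gives a relative version of the vanishing of $\ell^p$-cohomology for large $p$ in negative curvature; compare \cite{Pa}.

\begin{thm}
There is $p_0$ such that, for all $p_0<p<\infty$ and all $k\geq2$, restriction is an isomorphism
\[
H^k(G;\ell^pG)\to\bigoplus_{i=1}^mH^k(H_i;\ell^pG).
\]
\end{thm}

\begin{proof}
The real chains in $X$ form a projective resolution of $\R$ over $\R G$. So the left side is computed by the cochains on $\Delta(X)$ that are $p$-summable over the simplices of scale $r$, for every $r$. The right side is computed by the cochains on $\bigsqcup_P\Delta(P)$ with the same property. Call such cochains \emph{$\ell^p$-cochains}.

Let $\Phi$ be $\Pi$ or $\Psi$, and set $(\Phi^*f)(\sigma)=\E f(\Phi\sigma)$ for $\dim\sigma=j\geq1$. We claim that $\Phi^*$ preserves $\ell^p$-cochains for all $p$ above a constant independent of $j$.

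Let $\sigma$ have scale $r$. Take a connected subgraph $F$ with at most $jr$ edges that contains its vertices, and let $n$ be the maximum of $n_T(x,y)$ over the edges of $F$. Then $\Prob(n\geq t)\leq jrC_0e^{-t/C_0}$ and $n_T(\sigma)\leq jrn$. By the proofs of Lemmas \ref{median} and \ref{homotopy}, each simplex of $\Phi\sigma$ lies within $5Kr$ of $\pi_P(x)$ or $\pi_P(y)$, for some edge $xy$ of $F$ and some $P$ on $T[x,y]$. By Remark \ref{broken} and \eqref{dn}, it lies within $2K(n+1)+(5K+j)r$ of $\sigma$.

Set $\varepsilon=1/(4KC_0)$, which does not depend on $j$ or $r$. If $\kappa(\sigma,\tau)$ is the coefficient of $\tau$ in $\E\,\Phi\sigma$, the estimates above give
\[
\sum_\tau|\kappa(\sigma,\tau)|\,e^{\varepsilon d(\sigma,\tau)}\leq C(j,r).
\]
Therefore
\[
|(\Phi^*f)(\sigma)|^p\leq C(j,r)^p\sum_\tau e^{-p\varepsilon d(\sigma,\tau)}|f(\tau)|^p,
\]
where $\tau$ ranges over simplices of scale $5Kr$. The sum of the right side over all $\sigma$ of scale $r$ is finite once $e^{p\varepsilon}$ exceeds the degree of $X$. This proves the claim.

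If $f$ is an $\ell^p$-cocycle of degree $k$ on $\bigsqcup_P\Delta(P)$, then $\Pi^*f$ is an $\ell^p$-cocycle that extends it. So restriction is onto. If $f$ is an $\ell^p$-cocycle of degree $k\geq2$ on $\Delta(X)$ whose restriction is the coboundary of an $\ell^p$-cochain $g$, then Lemma \ref{homotopy} shows that $f$ is the coboundary of $\Pi^*g+\Psi^*f$. So restriction is injective.
\end{proof}

\end{document}
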